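\documentclass{article}
\usepackage[left=3.2cm,right=3.2cm]{geometry}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\1}{\mathbf{1}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\pv}{\mathrm{P.V.}\!}
\newcommand{\Uf}{U_{\mathrm{far}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumptions}
\theoremstyle{definition}\newtheorem{remark}{Remark}[section]

\title{The limit law of the maximal eigenvalue fluctuation\\ of a random Hermitian matrix}
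\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the limiting distribution of the largest deviation of the eigenvalues from their classical locations in one-cut regular unitary invariant ensembles, and more generally in one-cut regular $\beta$-ensembles for every $\beta>0$. Claeys, Fahs, Lambert and Webb proved for $\beta=2$ that this deviation, suitably normalized, is $(1+o(1))\log N$. We prove that after subtraction of $\log N-\frac34\log\log N$ it converges in law to a randomly shifted Gumbel variable, with a shift given by two critical Gaussian multiplicative chaos measures.

The main tool is an approximate Markov property of log-gases which holds uniformly over individual particles. It is proved by combining stochastic monotonicity with a change of variables, and it allows us to carry results on extreme values from the circle to the line.
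\end{abstract}

\tableofcontents

\section{Introduction and statement of results}\label{sec:intro}

Every eigenvalue of a large random Hermitian matrix stays very close to a deterministic location. This phenomenon is known as rigidity. The present article is about the eigenvalue that strays the furthest.

Consider first the Gaussian Unitary Ensemble (GUE), scaled so that its eigenvalues $\lambda_1\le\dots\le\lambda_N$ fill $[-1,1]$, and let $\kappa_j$ be the $j/N$-quantile of the semicircle law. Claeys, Fahs, Lambert and Webb \cite{CFLW} proved that $2N\max_j\sqrt{1-\kappa_j^2}\,|\lambda_j-\kappa_j|$ divided by $\log N$ tends to $1$ in probability. For the GUE, our main result (Theorem \ref{thm:rigidity}) reads
\begin{equation}\label{eq:GUE}
2N\max_{1\le j\le N}\Big\{\sqrt{1-\kappa_j^2}\,|\lambda_j-\kappa_j|\Big\}-\log N+\tfrac34\log\log N\ \Rightarrow\ \tfrac12G+\tfrac12\log\big(c\,|Z^+|+c\,e^{-2\pi}|Z^-|\big).
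\end{equation}
Here $c>0$ is a constant, $G$ is a standard Gumbel variable, and $|Z^\pm|$ are the total masses of two critical multiplicative chaos measures, independent of $G$.

We now place \eqref{eq:GUE} among earlier results. For $\beta$-ensembles, Bourgade, Mody and Pain \cite{BMP} obtained rigidity on the scale $\log N/N$. Following the predictions of \cite{FHK,FS}, they also conjectured that the centered maximum of the counting function converges to a randomly shifted Gumbel variable; see \cite{FLD} for related predictions. Bourgade, Lopatto and Zeitouni \cite{BLZ} extended the leading order of \cite{CFLW} to the bulk of all one-cut $\beta$-ensembles and of Wigner matrices, and noted that tightness remained open even in the Gaussian case. Augeri and Zeitouni \cite{AZ} found the second order term for a different field, the modulus of the characteristic polynomial of the Gaussian $\beta$-ensemble. To our knowledge, even the term $\frac34\log\log N$ in \eqref{eq:GUE} is new.

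Much more is known for the circular $\beta$-ensemble, which has a description by independent Verblunsky coefficients. There, tightness of the maximum is due to Chhaibi, Madaule and Najnudel \cite{CMN}, and convergence in law to Paquette and Zeitouni \cite{PZ}. Lambert, Najnudel, Paquette and Zeitouni \cite{LNPZ} recently identified the random shift as a critical Gaussian multiplicative chaos.

We use these results as input. We show that, given the particles outside a window, the displacements inside it are those of a fixed reference gas plus a harmonic function, up to a uniformly small error. The reference gases of the line and of the circle differ by a density which sees only macroscopic fluctuations. Given these fluctuations, the two models therefore have the same extreme values.

\subsection{Main result on eigenvalue rigidity}

Fix $\beta>0$, and let $\lambda_1\le\dots\le\lambda_N$ have density proportional to
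\begin{equation}\label{eq:model}
\prod_{i<j}|\lambda_i-\lambda_j|^\beta\prod_{j}e^{-\frac{\beta N}2V(\lambda_j)}.
\end{equation}
For $\beta=2$ these are the eigenvalues of a unitary invariant ensemble. The choice $V(x)=2x^2$ gives the Gaussian $\beta$-ensemble. The following conditions are implied by those of \cite{CFLW}.

\begin{assumption}[One-cut regular potential]\label{ass}
$V$ is real analytic on $\R$, and $V(x)/\log|x|\to\infty$ as $|x|\to\infty$. The equilibrium measure $\mu_V$ has density $\rho(x)=\psi_V(x)\sqrt{1-x^2}$ on $[-1,1]$, with $\psi_V>0$ there. The function $V(x)-2\int\log|x-t|\,d\mu_V(t)$ attains its minimum only on $[-1,1]$.
\end{assumption}

Let $F(x)=\mu_V((-\infty,x])$, define $\kappa_j\in[-1,1]$ by $F(\kappa_j)=j/N$, and set
\[
m_N=\log N-\tfrac34\log\log N,\qquad h_N(x)=\sqrt\beta\,\pi\big(\#\{j:\lambda_j\le x\}-NF(x)\big).
\]
By the central limit theorem for linear statistics \cite{Joh,BG}, the integrals of $h_N$ against polynomials converge jointly to those of a Gaussian field $X$ on $(-1,1)$. Its covariance and mean are
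\[
\Sigma(x,y)=\log\frac{1-xy+\sqrt{1-x^2}\sqrt{1-y^2}}{|x-y|},\qquad
\mathfrak m(x)=\frac{2-\beta}{2\pi\sqrt\beta}\int_{-1}^1\Sigma(x,y)\frac{\rho'(y)}{\rho(y)}\,dy .
\]
Let $Y=X\circ F^{-1}$, a field on $(0,1)$. Fix a smooth even probability density of compact support, and let $Y_\epsilon$ be the mollification of $Y$ by this density at scale $\epsilon$. The critical chaos measures of $\pm Y$ are the vague limits in probability
\begin{equation}\label{eq:Z}
Z^\pm(ds)=Z^\pm[Y](ds)=\lim_{\epsilon\to0}\epsilon\sqrt{\log(1/\epsilon)}\;e^{\pm\sqrt2\,Y_\epsilon(s)}\,ds .
\end{equation}
These limits exist, have no atoms and charge every interval, and they agree up to a constant with the other standard constructions \cite{DRSV,JSW,Pow}. Note that $Z^\pm[Y+f]=e^{\pm\sqrt2f}Z^\pm[Y]$ for every continuous, possibly random, $f$. We write $|Z^\pm|$ for the total masses.

\begin{theorem}\label{thm:rigidity}
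Let $\beta>0$ and let $V$ satisfy Assumptions \ref{ass}. Then $0<|Z^\pm|<\infty$ almost surely. There is a constant $c_\beta\in(0,\infty)$, not depending on $V$, such that for all $t\in\R$,
\begin{multline*}
\lim_{N\to\infty}\P\bigg[\pi\sqrt{\frac\beta2}\,N\max_{1\le j\le N}\Big\{\psi_V(\kappa_j)\sqrt{1-\kappa_j^2}\,|\lambda_j-\kappa_j|\Big\}\le m_N+t\bigg]\\
=\E\exp\Big(-c_\beta e^{-2t}\big(|Z^+|+e^{-\pi\sqrt{2\beta}}|Z^-|\big)\Big).
\end{multline*}
\end{theorem}

The asymmetry between $Z^+$ and $Z^-$ comes only from using the quantiles $j/N$ rather than $(j-\frac12)/N$. The constant $c_\beta$ is inherited from the circular ensemble and, as in \cite{PZ}, is not explicit.

\subsection{Main result on the counting function}

Theorem \ref{thm:rigidity} will follow from a description of the extreme values of $h_N$. For an open interval $O$, let $\mathrm{USC}(O)$ be the space of upper semicontinuous functions $O\to[-\infty,\infty]$. We say $\eta_n\to\eta$ if $\limsup_n\sup_K\eta_n\le\sup_K\eta$ for compact $K$ and $\liminf_n\sup_W\eta_n\ge\sup_W\eta$ for open $W$. This space is compact and metrizable \cite{Ver}. Its order is closed, and $(\eta,f)\mapsto\eta+f$ is continuous when $f$ is continuous and converges locally uniformly.

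To a point process on $O\times\R$ we attach the function which equals $y$ at $s$ for each point $(s,y)$, and $-\infty$ elsewhere. For a non-atomic Radon measure $Z$, let $\Pi_Z$ be the law of the function attached to a Poisson process of intensity $Z(ds)\sqrt2e^{-\sqrt2y}dy$. Thus $\Pi_Z(\sup_K\eta\le y)=\exp(-e^{-\sqrt2y}Z(K))$.

Let $\eta_N^\pm\in\mathrm{USC}((0,1))$ be the upper semicontinuous version of $\pm h_N\circ F^{-1}-\sqrt2m_N$. Convergence of $h_N$ will always mean uniform convergence of its primitive on $[-1,1]$.

\begin{theorem}\label{thm:max}
Under the conditions of Theorem \ref{thm:rigidity}, as $N\to\infty$,
\[
\Big(h_N,\ \eta_N^+,\ \eta_N^-,\ \sup_\R h_N-\sqrt2m_N,\ \sup_\R(-h_N)-\sqrt2m_N\Big)\Rightarrow\big(X,\eta^+,\eta^-,\sup\eta^+,\sup\eta^-\big).
\]
Conditionally on $X$, the functions $\eta^+$ and $\eta^-$ are independent, with laws $\Pi_{c_\beta Z^+}$ and $\Pi_{c_\beta Z^-}$.
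\end{theorem}

\begin{remark}
Let $d_N$ be the Kolmogorov distance between the empirical measure and $\mu_V$. Theorem \ref{thm:max} gives $\pi\sqrt{\beta/2}\,Nd_N-m_N\Rightarrow\frac12G+\frac12\log(c_\beta|Z^+|+c_\beta|Z^-|)$. Our method is restricted to monotone functions of the ordered eigenvalues, so it does not cover the modulus of the characteristic polynomial.\hfill$\blacksquare$
\end{remark}

\subsection{Comparison of log-gases}\label{sec:compare}

We next state the two results on which everything rests. Consider $N$ ordered particles on $\R$ with density proportional to $\prod_{i<j}|\lambda_i-\lambda_j|^\beta\prod_je^{-\beta U(\lambda_j)}$. Let $\fn$ be a continuous function increasing weakly from $0$ to $N$; for \eqref{eq:model} it is $NF$. Define $\gamma_j$, $v_j$ and $\fh$ by
\[
\fn(\gamma_j)=j-\tfrac12,\qquad v_j=v_j(\lambda)=\fn(\lambda_j)-j+\tfrac12,\qquad \fh(x)=\#\{j:\lambda_j\le x\}-\fn(x).
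\]
A \emph{window} is a set of labels $\I=\{p+1,\dots,p+n\}$. When working with a window, we make the affine change of variable which sends $I=\fn^{-1}((p,p+n))$ to $(-1,1)$. The window is \emph{$A$-regular} if the interval $[p-n/A,\,p+n+n/A]$ lies in $(0,N)$ and, on its preimage $J$ under $\fn$, we have $\fn'=n\varrho$ with
\[
\varrho\ge1/A,\qquad\|\varrho\|_{C^{10}(J)}\le A,\qquad\Big\|U'-\pv\int\frac{d\fn(t)}{\cdot-t}\Big\|_{C^{10}(J)}\le A.
\]
We assume that for some integer $1\le R\le n^{1/20}$ and some $\varepsilon\le\frac12$,
\begin{equation}\label{eq:apriori}
\P\big(\max_{1\le j\le N}|v_j|>R\big)\le\varepsilon .
\end{equation}

An outside configuration $y=(y_k)_{k\notin\I}$ is \emph{admissible} if $|v_k(y)|\le R$ for all $k\notin\I$. Let $\P^y$ be the conditional law of $(\lambda_i)_{i\in\I}$ given $y$. The \emph{reference law} $\nu$ is the law of $(v_i)_{i\in\I}$ under $\P^\gamma$, that is, with the outside particles frozen at their quantiles.

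Set $\ell=n^{-1/5}$ and $I_r=(-1-r,1+r)$. For $x\in I_\ell$ and $|t|>1+\ell$, define
\[
P(x,t)=\frac1{\pi|x-t|}\sqrt{\frac{(1+\ell)^2-x^2}{t^2-(1+\ell)^2}},\qquad b(x)=\sqrt{\frac{\ell}{(1+\ell)^2-x^2}},
\]
and
\begin{equation}\label{eq:H}
H(x)=\int_{|t|>1+\ell}P(x,t)\,u(t)\,dt,\qquad u(t)=\sum_{k\notin\I}\big(\1_{\gamma_k\le t}-\1_{y_k\le t}\big).
\end{equation}
The function $P(x,\cdot)$ is a probability density, the Poisson kernel of the half-Laplacian. For admissible $y$ we have $|u|\le R+1$. Off $I_\ell$ we also have $u=-\fh+\sigma$, where $\sigma(t)=\#\{j:\gamma_j\le t\}-\fn(t)$ is a deterministic sawtooth bounded by $\frac12$.

\begin{theorem}[Markov property]\label{thm:markov}
There is $C=C(A,\beta)$ such that the following holds for every $A$-regular window with $n\ge C$ satisfying \eqref{eq:apriori}, and every admissible $y$.
\begin{itemize}
\item[$(a)$] $\P^y(\max_{i\in\I}|v_i|>4R)\le4\varepsilon$.
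\item[$(b)$] For each choice of sign there is a coupling of $x\sim\P^y$ and $\xi\sim\nu$ such that, with probability at least $1-C(\varepsilon+n^{-1/4})$,
\[
\pm\big(v_i(x)-H(\gamma_i)-\xi_i\big)\le CR\,b(\gamma_i)\qquad\text{for all }i\in\I.
\]
\end{itemize}
\end{theorem}

The error $Rb$ is $\O(n^{-1/20})$ on compact subsets of $I$, and also on average over $I$. Our second result compares the reference laws of two windows, which may belong to different gases. We relabel both windows as $\{1,\dots,n\}$ and put $t_i=(i-\frac12)/n$.

\begin{theorem}\label{thm:tilt}
Let $\nu,\tilde\nu$ be the reference laws of two $A$-regular windows of the same size $n\ge C(A,\beta)$, and let $1\le R\le n^{1/20}$. On the set $\{\max_i|\xi_i|\le4R\}$,
\[
\log\frac{d\nu}{d\tilde\nu}(\xi)=\mathrm{const}+Q(\xi)+\O(R^3/n),\qquad Q(\xi)=\frac1{n^2}\sum_{i,j}a_2(t_i,t_j)\xi_i\xi_j+\frac1n\sum_ia_1(t_i)\xi_i,
\]
where the $C^3$ norms of $a_1,a_2$ and the implied constant depend only on $A$ and $\beta$.
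\end{theorem}

Several ideas behind these theorems are borrowed. Conditioning a log-gas on its outside particles goes back to \cite{BEY}, and changes of variables for $\beta$-ensembles to \cite{Joh,Shc,BFG}. Monotonicity in the boundary data is a classical consequence of Holley's inequality, and is a standard tool for line ensembles \cite{CH}. The use of a Markov property to identify an extremal process is modelled on the study of the Gaussian free field \cite{BL}. The new step is to combine a change of variables with a maximum principle, which removes the influence of the microscopic boundary layer.

\subsection{Outline of the article}

Section \ref{sec:prelim} collects preliminary estimates. In Section \ref{sec:circle} we put the known results for the circular ensemble in the form that we need. Assuming the results of Section \ref{sec:compare}, we treat the bulk of the Gaussian $\beta$-ensemble in Section \ref{sec:bulk}. In Section \ref{sec:rigidity} we handle the edges, pass to general $V$, and prove Theorems \ref{thm:rigidity} and \ref{thm:max}. Theorems \ref{thm:markov} and \ref{thm:tilt} are proved in Section \ref{sec:proofs}, independently of Sections \ref{sec:prelim}--\ref{sec:rigidity}.

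Throughout, $C,c>0$ are constants independent of $N$ and $n$. We write $\|\cdot\|_q$ for the norm of $L^q(\P)$, and $\bar g(K)$ for the average of a function $g$ over an interval $K$.

\section{Preliminary estimates}\label{sec:prelim}

\subsection{Tilting by macroscopic statistics}

The following form of Le Cam's third lemma will be used three times.

\begin{lemma}\label{lem:lecam}
Suppose that $d\P_N'=c_Ne^{Q_N}d\P_N$ on an event $A_N$ whose probability tends to $1$ under both measures, where $c_N$ is a constant. Suppose that $Q_N$ is tight under $\P'_N$, and that $(\Xi_N,\eta_N,Q_N)\Rightarrow(\Xi,\eta,Q)$ under $\P_N$, where $Q$ is a real function of $\Xi$. Then $\P'_N$ is contiguous to $\P_N$, and under $\P_N'$ the pair $(\Xi_N,\eta_N)$ converges to the law of $(\Xi,\eta)$ weighted by $e^Q/\E e^Q$. In particular, the two limit laws of $\Xi$ are equivalent, and the conditional law of $\eta$ given $\Xi$ is the same for both.
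\end{lemma}

\begin{proof}
For bounded $\Phi$ and $\chi\in C_c(\R)$ we have $\E_N'[\Phi\chi(Q_N)\1_{A_N}]=c_N\E_N[\Phi\chi(Q_N)e^{Q_N}\1_{A_N}]$. Take $\Phi=1$ and $0\le\chi\le1$ equal to $1$ on a large interval. By tightness, $c_N$ stays in a compact subset of $(0,\infty)$, and contiguity follows. Now let $\Phi$ be a continuous function of $(\Xi_N,\eta_N)$, send $N\to\infty$ along a subsequence on which $c_N$ converges, and let $\chi\uparrow1$.
\end{proof}

\subsection{The Gaussian ensemble}

In this subsection $V(x)=2x^2$ and $\fn=NF$. We use two results of Bourgade, Mody and Pain \cite[Theorem 1.1 and Corollary 1.6]{BMP}. There is $y_0\in(0,1)$ such that for $q\ge1$, $|x|\le1$, $0<y\le y_0$ and $0\le t\le N^{2/3}$,
\begin{equation}\label{eq:BMP}
\Big\|\int\frac{d\fh(s)}{s-x-iy}\Big\|_q\le\frac{Cq}y,\qquad\P\big(\max_j|\lambda_j|>1+tN^{-2/3}\big)\le Ce^{-ct^{3/4}}.
\end{equation}
We fix the scales
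\[
R=\lceil(\log N)^3\rceil,\quad n_0=e^{(\log N)^{1/3}},\quad\Theta=(\log N)^{1/2},\quad r_0=N^{-2/3}(\log N)^{1/3}.
\]

\begin{lemma}\label{lem:avg}
There is an event $\cE$ with $\P(\cE^c)\le\varepsilon_N:=Ce^{-c(\log N)^{1/4}}$ and with the following properties.
\begin{itemize}
\item[$(a)$] On $\cE$ we have $|\lambda_j|\le1+r_0$ and $|v_j|\le R$ for all $j$. Moreover $|v_j|\le C(\log N)^{2/3}$ if $\min(j,N-j)\le2n_0$.
\item[$(b)$] Let $K'\subset K$ be intervals such that either $K\subset[-1,1]$, or $K'$ meets $[-1+\Theta r_0,1-\Theta r_0]$. Then for $q\ge1$,
\[
\big\|\1_\cE\big(\bar\fh(K)-\bar\fh(K')\big)\big\|_q\le Cq\Big(1+\log\frac{|K|}{|K'|}\Big).
\]
If $K$ meets $[-1+\Theta r_0,1-\Theta r_0]$ and contains $1$ or $-1$, then $\|\1_\cE\bar\fh(K)\|_q\le Cq$.
\end{itemize}
\end{lemma}

\begin{proof}
\underline{Step 1: intervals inside the support.} Let $K'\subset K\subset[-1,1]$ with $|K'|\ge|K|/2$. Then $\bar\fh(K)-\bar\fh(K')=\int f\,d\fh$ for a piecewise linear $f$ supported in $K$, with $|f|\le1$, $|f'|\le2/|K|$ and $\int|f''|\le C/|K|$. Let $r=\min(|K|,y_0)$ and $\tilde f(x+iy)=(f(x)+iyf'(x))\chi(y/r)$, where $\chi$ is a smooth cutoff supported in $[-1,1]$. The Helffer--Sj\"ostrand formula and \eqref{eq:BMP} give
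\[
\Big\|\int f\,d\fh\Big\|_q\le Cq\iint\frac{|\bar\partial\tilde f|}{|y|}\,dx\,dy\le Cq.
\]
Iterating over dyadic scales proves the first bound in (b) when $K\subset[-1,1]$, without the indicator.

\underline{Step 2: the edge.} Let $f_r(x)=r^2/((x+1)^2+r^2)$. By \eqref{eq:BMP} at the point $-1+ir$, we have $\|\int f_r\,d\fh\|_q\le Cq$ for $r\le y_0$. Also $\int f_{r_0}\,d\fn\le CNr_0^{3/2}=C\Theta$. Use these facts with $q=\Theta$, the second bound in \eqref{eq:BMP}, and symmetry. We obtain an event $\cE_0$, with $\P(\cE_0^c)\le Ce^{-c(\log N)^{1/4}}$, on which $\fh(x)=0$ for $|x|>1+r_0$ and $|\fh(x)|\le C\Theta$ for $|x|\ge1-r_0$.

Let $K_t=[-1,-1+t]$. On $\cE_0$, two integrations by parts give
\[
\int f_r\,d\fh=\int_0^2tf_r''(t-1)\,\bar\fh(K_t)\,dt-2f_r'(1)\,\bar\fh(K_2)+\O(\Theta r_0/r).
\]
The main terms are the integral of $\bar\fh(K_t)$ against a signed measure $w(dt)$. Its total mass is $1-f_r(1)\ge\frac12$, and $\int(1+|\log(t/r)|)\,|w|(dt)\le C$. Replacing $\bar\fh(K_t)$ by $\bar\fh(K_r)$ with the help of Step 1, we get
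\begin{equation}\label{eq:anchor}
\|\1_{\cE_0}\bar\fh(K_r)\|_q\le Cq+C\Theta r_0/r .
\end{equation}
By Step 1 this extends to all $r\le2$. Since $\int_{|x|>1}|\fh|\le C\Theta r_0$ on $\cE_0$, the last claim of (b) follows, for any $\cE\subset\cE_0$. It remains to prove the first claim when $K\not\subset[-1,1]$. We apply the last claim to $K$, and also to $K'$ if $K'\not\subset[-1,1]$. Otherwise we compare $K'$ with $K\cap[-1,1]$ by Step 1.

\underline{Step 3: individual particles.} By Step 1 and \eqref{eq:anchor} with $r=\max(r_0,1+\gamma_{j+1})$,
\[
\big\|\1_{\cE_0}\bar\fh([\gamma_j,\gamma_{j+1}])\big\|_q\le Cq\log(j+\Theta)+C\Theta,\qquad j\le\tfrac{2N}3 .
\]
Since $\fh+\fn$ is nondecreasing, the values of $\fh$ on $[\gamma_j,\gamma_{j+1}]$ are controlled, up to an error $2$, by its averages on the two neighbouring intervals. Markov's inequality and a union bound now give (a). We take $q=\log N$ for the bound on all $j$, and $q=\log n_0$ for the bound on $j\le3n_0$, and use symmetry for the right half.
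\end{proof}

In particular, for all intervals $K\subset[-1,1]$,
\begin{equation}\label{eq:holder}
\Big\|\1_\cE\int_Kh_N\Big\|_2\le C|K|^{3/4}.
\end{equation}
By Kolmogorov's criterion and the central limit theorem, $h_N\Rightarrow X$.

We also record an identity valid for any gas. Put $\tau_j=\fn(\lambda_j)$ and let $k$ be an integer. Then $\int_{\fn\le k}\fh\,d\fn=\sum_j(k-\tau_j)_+-k^2/2$, while $-\sum_{j\le k}v_j=\sum_{j\le k}(k-\tau_j)-k^2/2$. Hence, if $\max_j|v_j|\le R$,
\begin{equation}\label{eq:sums}
\sum_{j\le k}v_j=-\int_{\fn\le k}\fh\,d\fn+\O(R^2).
\end{equation}

\section{Extreme values on the circle}\label{sec:circle}

The circular $\beta$-ensemble is the law of $0\le s_1\le\dots\le s_N<1$ with density proportional to $\prod_{i<j}|\sin\pi(s_i-s_j)|^\beta$. Under $\lambda=-\cot\pi s$ it becomes a gas as in Section \ref{sec:compare}, with $\fn(\lambda)=Ns$ and $U(x)=(\frac{N-1}2+\frac1\beta)\log(1+x^2)$. For this gas,
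\[
U'(x)-\pv\int\frac{d\fn(t)}{x-t}=\Big(\frac2\beta-1\Big)\frac x{1+x^2}.
\]
Let $\bar v$ be the mean of the $v_j$. Then $h^\circ_N=\sqrt\beta\pi(\fh+\bar v)$, viewed as a function of $s\in\R/\mathbb Z$, has mean zero. Let $\eta_N^{\circ,\pm}$ be the upper semicontinuous version of $\pm h_N^\circ-\sqrt2m_N$. Let $Y^\circ$ be the centered Gaussian field with covariance $-\log|2\sin\pi(s-s')|$.

\subsection{Known results}

In this section only, $n=N-1$ and $\theta=2\pi s$. Write $\{\cdot\}\in[0,2\pi)$ for the remainder modulo $2\pi$. The representation by orthogonal polynomials on the unit circle (see \cite[Section 1.1]{PZ}) gives
\begin{equation}\label{eq:prufer}
\tfrac2{\sqrt\beta}\,h_N^\circ=\varphi_n(\theta)+\pi-\{N\theta+\varphi_n(\theta)+\alpha\}.
\end{equation}
Here $\varphi_n(\theta)=-2\,\mathrm{Im}\log\Phi_n^*(e^{i\theta})$ is a stationary continuous field, and $\alpha$ is an independent uniform angle. We use the following results. The first two are the case $\sigma=i$ of the theorems on the maximum and on the extremal process in \cite[Section 1]{PZ}.

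\begin{itemize}
\item[(C1)] There are a finite random measure $\D$ on the circle and a constant $C>0$ such that $\P(\max\varphi_n-\sqrt{8/\beta}\,m_n\le y)\to\E\exp(-Ce^{-\sqrt{\beta/2}\,y}|\D|)$.
\item[(C2)] For an integer $k$, let $\theta_j=2\pi jk/n$ and $f_j(t)=\varphi_n(\theta_j+t/n)-\sqrt{8/\beta}\,m_n$, where $t\in[-2\pi k,0]$ and $1\le j\le\lceil n/k\rceil$. There are deterministic measures $p_k$ on $C[-2\pi k,0]$ with the following property. Fix $B>0$, and keep only points with $|\max f|\le B$. Then the points $(\theta_j,f_j)$ can be coupled with a Cox process $(\theta,f)$ of intensity $\D\otimes p_k$ so that, with probability $1-o(1)$, the two configurations are in a bijection which changes $\theta$ by $o(1)$ and $e^f$ by $o(1)$ uniformly. Here $n\to\infty$ first and then $k\to\infty$.
\item[(C3)] $\D$ has the law of a constant multiple of $Z^+[Y^\circ]$ \cite[Theorem 1.9]{LNPZ}.
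\item[(C4)] $Y^\circ$ is measurable with respect to $Z^+[Y^\circ]$ \cite[Theorem A]{Vih}.
\item[(C5)] $\E|\sum_je^{2\pi iks_j}|^2\le Ck$ for $1\le k\le N/2$, and the Fourier coefficients of $h_N^\circ$ converge jointly to those of $Y^\circ$ \cite{JM}.
\end{itemize}

By (C1) and reflection, the event $\cE=\{\sup|h^\circ_N|\le2\log N\}$ has probability tending to $1$. Thus \eqref{eq:apriori} holds with $R=\lceil(\log N)^3\rceil$ and $\varepsilon\to0$.

The bound \eqref{eq:holder} holds for $h_N^\circ$ and all arcs $K$. This is trivial if $|K|\le N^{-1/2}$. Otherwise, replace $\1_K$ by its Fej\'er mean of order $N/2$. This costs $\O(N^{-1}\log^2N)$ on $\cE$, and by (C5) the remaining integral has second moment at most $C\sum_k\min(|K|,1/k)^2/k$. Consequently $h_N^\circ\Rightarrow Y^\circ$, in the sense of primitives.

\subsection{Joint convergence with the field}

Statement (C2) concerns $\varphi_n$ rather than the counting function, and it says nothing about the joint law with $Y^\circ$. We supply both points. The idea of identifying a chaos through its behaviour under Cameron--Martin shifts is taken from \cite{Sha}.

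\begin{proposition}\label{prop:circle}
There is $c_\beta\in(0,\infty)$ such that, for each sign, $(h_N^\circ,\eta_N^{\circ,\pm})\Rightarrow(Y^\circ,\eta)$, where $\eta$ has conditional law $\Pi_{c_\beta Z^\pm[Y^\circ]}$ given $Y^\circ$.
\end{proposition}

\begin{proof}
By reflection it is enough to treat the sign $+$. Let $(Y^\circ,\eta)$ be a subsequential limit.

\underline{Step 1: the law of $\eta$.} In this step we measure heights in the units of \eqref{eq:prufer}, and write $\hat\eta=2\eta/\sqrt\beta$. For $f\in C[-2\pi k,0]$, set
\[
g_\alpha(f)=\sup_t\big(f(t)+\pi-\{t+f(t)+\alpha\}\big)=\pi-\alpha+\sup_t\Big(2\pi\Big\lfloor\frac{t+f(t)+\alpha}{2\pi}\Big\rfloor-t\Big).
\]
Then $|g_\alpha(f)-\max f|\le\pi$, and $g_\alpha(f)$ involves only the values of $f$ within $2\pi$ of its maximum. Moreover,
\begin{equation}\label{eq:gmono}
g_\alpha(f)+\alpha\le g_{\tilde\alpha}(\tilde f)+\tilde\alpha\qquad\text{whenever }f+\alpha\le\tilde f+\tilde\alpha.
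\end{equation}
Since $N\theta_j\equiv\theta_j$ modulo $2\pi$, the supremum of \eqref{eq:prufer} over the $j$th arc is $\sqrt{8/\beta}\,m_n+g_{\alpha'+\theta_j}(f_j)$, up to an error $\O(k/n)$ in the phase. Here $\alpha'=\alpha+\sqrt{8/\beta}\,m_n$. By stationarity of $\varphi_n$, fixing the value of $\alpha$ changes the law of $h_N^\circ$ only through a rotation by $\O(1/N)$. To compute the law of $\eta$, we may therefore give $\alpha'$ any deterministic value.

Choose $B_i\to\infty$, and then $k_i\to\infty$ so fast that the errors in (C2) vanish as $i\to\infty$, also for $f$ itself at heights above $-B_i-2\pi$. By (C1), points with $\max f_j>B_i$ can be ignored. Define
\[
\tau_i(\alpha,y)=p_{k_i}\big(|\max f|\le B_i,\ g_\alpha(f)>y\big),\qquad
\underline\tau=\liminf_i\inf_\alpha\tau_i(\alpha,\cdot),\qquad\overline\tau=\limsup_i\sup_\alpha\tau_i(\alpha,\cdot).
\]
Let $K$ be the arc $0\le\theta\le\delta$, and let $\mathcal L(t)=\E e^{-t\D(K)}$. By \eqref{eq:gmono}, for large $i$, a point $(\theta_j,f_j)$ in a slight enlargement of $K$ and its partner $f$ in (C2) satisfy
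\[
g_{\alpha'-\delta}(f)-3\delta\le g_{\alpha'+\theta_j}(f_j)\le g_{\alpha'+2\delta}(f)+3\delta,
\]
and the phase error can be absorbed as well. We choose $\alpha'$ so that $\alpha'+2\delta$ nearly attains the infimum in $\underline\tau$, and then so that $\alpha'-\delta$ nearly attains the supremum in $\overline\tau$. Since $\D$ has no atoms, this gives
\[
\mathcal L\big(\underline\tau(y-4\delta)\big)\le\P\big(\sup\nolimits_K\hat\eta\le y\big)\le\mathcal L\big(\overline\tau(y+4\delta)\big).
\]
As $\mathcal L$ is strictly decreasing, $\overline\tau(y+4\delta)\le\underline\tau(y-4\delta)$ for every small $\delta$. Hence, for $y$ outside a countable set, $\tau_i(\alpha,y)$ converges uniformly in $\alpha$ to a nonincreasing function $\tau(y)$. This function does not depend on the subsequence.

Applying (C2) to finitely many disjoint arcs, we find that $\hat\eta$ is the function attached to a Cox process of intensity $\D\otimes(-d\tau)$. Comparison with (C1) gives $\tau(y)\asymp e^{-\sqrt{\beta/2}\,y}$. We now return to the original units and absorb the constant of (C3) into $\tau$. Then $\D$ has the law of $Z^+[Y^\circ]$, and $\tau(y)\asymp e^{-\sqrt2y}$.

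\underline{Step 2: shifts.} Let $f$ be smooth with mean zero, and move each particle $s_j$ to $s_j-f(s_j)/(\sqrt\beta\pi N)$. This changes $h_N^\circ$ into $h_N^\circ+f+o(1)$, up to a reparametrization by $\O(1/N)$. Let $T$ be the inverse of this map, and let
\[
\Gamma(s,t)=\log\frac{\sin\pi(Ts-Tt)}{\sin\pi(s-t)}.
\]
The new law has density $\exp\big(\frac\beta2\sum_{i,j}\Gamma(s_i,s_j)+(1-\frac\beta2)\sum_i\log T'(s_i)\big)$ with respect to the old one. The function $N\Gamma$ converges in $C^\infty$ on the torus. On $\{\sup|h_N^\circ|\le R\}$, expansion around the uniform measure shows that the density equals $c_N\exp(\int gh_N^\circ+o(1))$, for a fixed smooth $g$.

By Lemma \ref{lem:lecam}, the law of $(Y^\circ+f,\eta+f)$ has a density $M_f(Y^\circ)$ with respect to the law of $(Y^\circ,\eta)$. Looking at the first marginal, we see that $M_f$ is the Cameron--Martin density.

\underline{Step 3: identification.} By the law of large numbers, the directing measure is a function of $\eta$:
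\[
\D(K)=\lim_{y\to-\infty}\frac{\#\{s\in K:\eta(s)>y\}}{\tau(y)}.
\]
By Step 2, this limit also exists for $\eta+f$. Taking $f=t$ on $K$, we see that $\tau(y-t)/\tau(y)$ converges as $y\to-\infty$. The limit is multiplicative and monotone in $t$. Since $\tau(y)\asymp e^{-\sqrt2y}$, it equals $e^{\sqrt2t}$. So replacing $\eta$ by $\eta+f$ multiplies $\D$ by $e^{\sqrt2f}$.

For bounded measurable $\Phi$, Step 2 and the Cameron--Martin theorem now yield
\[
\E\big[\Phi(\D)M_f(Y^\circ)\big]=\E\,\Phi(e^{\sqrt2f}\D)=\E\,\Phi\big(e^{\sqrt2f}Z^+[Y^\circ]\big)=\E\big[\Phi(Z^+[Y^\circ])M_f(Y^\circ)\big].
\]
The functions $M_f$ span a dense subspace of $L^2(\sigma(Y^\circ))$, so $\D=Z^+[Y^\circ]$ almost surely. By (C4), conditioning on $Y^\circ$ is the same as conditioning on $\D$. Given $Y^\circ$, the process is therefore Poisson with intensity $Z^+[Y^\circ]\otimes(-d\tau)$.

By Step 2, the same kernel gives the law of $\eta+f$ given $Y^\circ+f$. This forces $\tau(y-t)=e^{\sqrt2t}\tau(y)$, that is, $\tau(y)=c_\beta e^{-\sqrt2y}$.
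\end{proof}

\begin{lemma}\label{lem:singular}
Almost surely, $Z^+[Y^\circ]$ and $Z^-[Y^\circ]$ are mutually singular.
\end{lemma}

\begin{proof}
Let $Y_k$ be the $k$th Fourier partial sum of $Y^\circ$, so that $Z^\pm[Y^\circ]=e^{\pm\sqrt2Y_k}Z^\pm[Y^\circ-Y_k]$. The measure $\sqrt{dZ^+dZ^-}$ is thus a function of $Y^\circ-Y_k$ for every $k$. By the zero-one law it is deterministic, and by rotation invariance it equals $c\,ds$.

Suppose $c>0$. Then the density $r(s)$ of the absolutely continuous part of $Z^+$ lies in $(0,\infty)$ almost everywhere. But $\log r(s)$ is the sum of $\sqrt2Y_k(s)$ and an independent variable, and the variance of $Y_k(s)$ tends to infinity. Hence $\P(|\log r(s)|\le M)=0$ for all $M$, which is a contradiction.
\end{proof}

\section{Extreme values in the bulk}\label{sec:bulk}

In this section $V(x)=2x^2$. Our goal is the following statement.

\begin{proposition}\label{prop:bulk}
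For the Gaussian $\beta$-ensemble, $(h_N,\eta_N^+,\eta_N^-)\Rightarrow(X,\eta^+,\eta^-)$, with the limit described in Theorem \ref{thm:max}.
\end{proposition}

Fix an interval $O=(s_0,s_1)$ with rational endpoints $0<s_0<s_1<1$. Consider the window $\I=\{j:s_0N<j\le s_1N\}$, both in the Gaussian and in the circular ensemble. These two windows are regular, with $A$ depending only on $O$, and \eqref{eq:apriori} holds with $\varepsilon\to0$. Define
\[
Y_N(s)=-\sqrt\beta\pi\,v_{\lceil Ns\rceil},\qquad H_N(s)=-\sqrt\beta\pi\,H(\gamma_{\lceil Ns\rceil}).
\]
In the circular case we subtract $\bar v$ from both $v$ and $H$ in these definitions. This does not affect $Y_N-H_N$.

By \eqref{eq:sums}, the primitive of $Y_N$ converges to that of $Y$, jointly with $h_N$. Next, $\pm h_N$ has its local maxima at the particles, and its value at $\lambda_j$ is $\mp\sqrt\beta\pi v_j+\sqrt\beta\pi/2$. On $\cE$ the position of $\lambda_j$ in the variable $s$ is $j/N+\O(R/N)$. We may therefore replace $\eta_N^\pm$ by $\pm Y_N+\sqrt\beta\pi/2-\sqrt2m_N$, and we do so in this section. The same remarks apply on the circle.

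\subsection{The harmonic part}

\begin{lemma}\label{lem:Hconv}
In both ensembles, jointly with the counting function, $H_N$ converges in law in $L^1(O)$ and locally uniformly on $O$. The limit $H_O$ is continuous on $O$ and is measurable with respect to the limit field.
\end{lemma}

\begin{proof}
Insert $u=-\fh+\sigma$ in \eqref{eq:H}. The sawtooth $\sigma$ is bounded and tends weakly to zero, so its contribution vanishes in the limit. In the Gaussian case, the part of $\fh$ outside the support of $\mu_V$ has $L^1$ norm $\O(Rr_0)$ on $\cE$, and is negligible too. In the circular case we integrate in the variable $s$, in which the measure $P(x,t)\,dt$ is smooth near $t=\infty$.

Now integrate by parts in $t$. For $x$ in a compact subset of $I$, both $\partial_tP$ and $\partial_x\partial_tP$ are $\O((|t|-1-\ell)^{-3/2})$ near the endpoints of $I_\ell$. By \eqref{eq:holder}, the region within distance $\delta$ of these endpoints contributes $\O(\delta^{1/4})$ in $L^2(\P)$, on $\cE$, to $H(x)$ and to $H'(x)$. The rest converges, being a continuous functional of the primitive of the counting function. Letting $\delta\to0$ gives locally uniform convergence and measurability.

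The same computation bounds the $L^2(\P)$ norm of $\1_\cE H_N$, at the point corresponding to $x\in I$, by $C(1-|x|)^{-1/4}$. This gives convergence in $L^1(O)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:bulk}}

We pass to a subsequence along which all the objects below converge, for all rational $O$. It suffices to identify the limit $(Y,\eta^+,\eta^-)$.

\underline{Step 1: the Markov property in the limit.} Define the inside data
\[
\zeta_N=\Big(\Xi_N,\ \eta_N^+|_O-H_N,\ \eta_N^-|_O+H_N\Big),\qquad\Xi_N(s)=\int_{s_0}^s(Y_N-H_N),
\]
an element of $C(\bar O)\times\mathrm{USC}(O)^2$. It is a function of the vector $(v_i-H(\gamma_i))_{i\in\I}$. Let $\zeta_N^{\rm ref}$ be the same function of $\xi\sim\nu$. The outside data $\omega_N$ consist of $H_N$, the primitive of $Y_N\1_{O^c}$, and the restrictions of $\eta^\pm_N$ to $(0,1)\setminus\bar O$. Up to negligible rounding at $s_0$ and $s_1$, they are functions of the outside particles.

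Apply Theorem \ref{thm:markov} conditionally on the outside particles. In each of its two couplings, $\xi$ is independent of $\omega_N$. The increments $\Xi_N(s')-\Xi_N(s)$ for $s<s'$ are monotone functions of the vector, so the two couplings transfer tightness from $\zeta_N$ to $\zeta_N^{\rm ref}$.

In the limit we get two couplings of $\zeta$ and $\zeta^{\rm ref}$. In the first, the real variables $\Xi(s)$, $\sup_K(\eta^+-H_O)$ and $-\sup_K(\eta^-+H_O)$, for $K\subset O$ compact, are all at most their counterparts for $\zeta^{\rm ref}$. In the second they are all at least their counterparts. Each of them thus has the same law as its counterpart, and so $\zeta=\zeta^{\rm ref}$ almost surely in the first coupling. We conclude that $\zeta$ has the law of $\zeta^{\rm ref}$ and is independent of $\omega$.

By Lemma \ref{lem:Hconv}, $H_O$ and $\Xi$ are functions of $Y$. Conversely, $Y$ is a function of $\omega$ and $\Xi$. This proves the following.
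\begin{itemize}
\item[$(*)$] Given $Y$ and the restrictions of $\eta^\pm$ to $(0,1)\setminus\bar O$, the pair $(\eta^+-H_O,\eta^-+H_O)|_O$ is distributed as the last two components of $\zeta^{\rm ref}$ given that the first one equals $\Xi$.
\end{itemize}

\underline{Step 2: comparison with the circle.} The argument of Step 1 also shows that the circular inside data $\zeta^\circ$ have the law of the circular reference $\zeta^{\circ,\rm ref}$. By Proposition \ref{prop:circle}, given $Y^\circ$, the function $\eta^{\circ,\pm}\mp H^\circ_O$ has law $\Pi_{c_\beta Z^\pm[Y^\circ-H_O^\circ]}$ on $O$. This law depends only on the first component of $\zeta^\circ$. So for the circular reference, the second and third components have conditional laws $\Pi_{c_\beta Z^\pm[\Xi']}$ given the first component $\Xi$, where $\Xi'$ is the distributional derivative.

We now apply Theorem \ref{thm:tilt} to the two windows. Along a further subsequence, $a_1$ and $a_2$ converge in $C^2$. After summation by parts, $Q$ is then a fixed continuous function of $\Xi_N$ plus $o(1)$ in probability, and it is tight under both reference laws. Theorem \ref{thm:markov}(a) and Lemma \ref{lem:lecam} show that the two references have equivalent laws of $\Xi$, and the same conditional laws given $\Xi$. The functional \eqref{eq:Z}, being a limit in probability, is the same under equivalent laws.

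Combining this with $(*)$ and adding back $H_O$, we find that $\eta^\pm|_O$ has conditional law $\Pi_{c_\beta Z^\pm[Y]}$ given $Y$. Since $O$ is arbitrary, the same holds on $(0,1)$. The equivalence of the laws of $\Xi$ and Lemma \ref{lem:singular} also show that $Z^+[Y]$ and $Z^-[Y]$ are mutually singular.

\underline{Step 3: independence of $\eta^+$ and $\eta^-$.} By $(*)$, given $Y$, the restrictions of the pair $(\eta^+,\eta^-)$ to disjoint rational open intervals are independent. Let $K\subset(0,1)$ be a compact rational interval, let $g^\pm:K\to(-\infty,\infty]$ be step functions, and let $E^\pm=\{\eta^\pm\le g^\pm\text{ on }K\}$. Split $K$ into $L$ equal intervals $O_l$; almost surely $\eta^\pm=-\infty$ at their endpoints.

Given $Y$, let $p_l^\pm$ be the probability that $\eta^\pm\le g^\pm$ fails on $O_l$, and let $p_l$ be the probability that both inequalities fail there. Then $p_l^\pm\le CZ^\pm(O_l)$, and both $p_l$ and $p_l^+p_l^-$ are at most $\min(p_l^+,p_l^-)$. Therefore
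\begin{align*}
\big|\P(E^+\cap E^-|Y)-\P(E^+|Y)\P(E^-|Y)\big|&=\Big|\prod_l(1-p_l^+-p_l^-+p_l)-\prod_l(1-p_l^+)(1-p_l^-)\Big|\\
&\le C\sum_l\min\big(Z^+(O_l),Z^-(O_l)\big).
\end{align*}
By mutual singularity, the last sum tends to $0$ as $L\to\infty$. The events $E^\pm$ determine the laws of $\eta^\pm$, so the proof is complete.\qed

\section{Eigenvalue rigidity}\label{sec:rigidity}

We first show that the edges do not contribute to the maximum. Until Section \ref{sec:final}, we continue to take $V(x)=2x^2$.

\subsection{Estimates for mesoscopic windows}

Consider a window with $n\ge n_0$ and $d:=\min(p,N-p-n)\ge n/10$. All such windows are $A$-regular for a fixed $A$, and satisfy \eqref{eq:apriori} with $\varepsilon=\varepsilon_N$. Let $\B\subset\I$ be the set of labels at distance at least $n/10$ from the ends of $\I$. For a vector $\xi=(\xi_i)_{i\in\I}$, let $S(\xi)=\max_k|n^{-1}\sum_{i\le k}\xi_i|$.

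\begin{lemma}\label{lem:window}
For each fixed $q\ge2$, uniformly over these windows and over $s\ge1$,
\[
\Big\|\1_\cE\max_{i\in\B}|H(\gamma_i)|\Big\|_q\le C\log\Big(2+\frac dn\Big),\qquad\nu(S>s)\le C\big(s^{-q}+\varepsilon_N+n^{-1/4}\big).
\]
\end{lemma}

\begin{proof}
For $|t|>1+\ell$, let $K_t$ be the interval joining $t$ to the nearer endpoint of $I_\ell$. Integration by parts in \eqref{eq:H} gives
\[
H(x)=\int\bar u(K_t)\,|K_t|\,|\partial_tP(x,t)|\,dt,
\]
and $|K_t||\partial_tP(x,t)|\,dt$ is a probability measure. Its integral of $|\log|K_t||$ is at most $C\Lambda(x)$, where $\Lambda(x)=1+|\log(1-|x|)|$. Also $|\partial_x\partial_tP|\le C|\partial_tP|/(1-|x|)$.

Recall that $u=-\fh+\O(1)$ on $K_t$. Lemma \ref{lem:avg}(b), applied to the convex hull of $K_t\cup I$, gives $\|\1_\cE(\bar u(K_t)+\bar\fh(I))\|_q\le C(1+|\log|K_t||)$. Hence
\[
\big\|\1_\cE\big(H(x)+\bar\fh(I)\big)\big\|_q\le C\Lambda(x),\qquad\|\1_\cE H'(x)\|_q\le\frac{C\Lambda(x)}{1-|x|}.
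\]
Comparing $I$ with an interval that reaches the nearer edge gives $\|\1_\cE\bar\fh(I)\|_q\le C\log(2+d/n)$. The first claim follows.

By Lemma \ref{lem:avg}(b) and Kolmogorov's criterion, $\1_\cE\sup_{x\in I}|\int_{-1}^x(\fh-\bar\fh(I))|$ is bounded in $L^q$. An integration by parts allows us to insert the weight $\varrho$. Together with \eqref{eq:sums} and the above bound on $H+\bar\fh(I)$, this shows that $\|\1_\cE S((v_i-H(\gamma_i))_i)\|_q\le C$. The largest and the smallest partial sum are increasing functions of the vector. The two couplings of Theorem \ref{thm:markov} therefore give the second claim.
\end{proof}

\subsection{Edge rigidity}

Let $M_N=\pi^{-1}\sqrt{2/\beta}\,m_N$. This is the height $\sqrt2m_N$ expressed in the units of $v_j$.

\begin{proposition}\label{prop:edge}
There are $c,C,k_0>0$ such that for all large $N$ and all $k\ge k_0$ with $2^{-k}N\ge n_0$,
\[
\P\Big(\max_{2^{-k-1}N<j\le2^{-k}N}|v_j|>M_N-ck\Big)\le Ck^{-2}.
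\]
\end{proposition}

\begin{proof}
We bound $\max v_j$; the argument for $\max(-v_j)$ is the same. Take the window $\I=\{j:2^{-k-2}N<j\le2^{-k+1}N\}$, of size $n$ and with reference law $\nu$. Its set $\B$ contains the labels in question. Let $L=\lceil e^{\delta k}\rceil$, where $\delta>0$ is a small constant, and let $N'=4Ln$. Then $N'\le N$. We will compare $\I$ with a bulk window of the ensemble of size $N'$.

Note that $\log N\ge\log N'\ge\delta k$ and $n\ge n_0\ge e^{ck^{1/3}}$. So all the errors $\varepsilon_N$, $\varepsilon_{N'}$, $n^{-1/4}$ and $1/L$ are at most $\epsilon_k:=Ce^{-ck^{1/4}}$.

\underline{Step 1: a tail bound for a bulk window.} In the ensemble of size $N'$, split the labels in $(N'/4,N'/2]$ into $L$ windows $\I_l$ of size $n$. Denote their inner sets by $\B_l$ and their reference laws by $\nu_l$. By Proposition \ref{prop:bulk}, there is a constant $C_0$ such that the events $E_l=\{\max_{\B_l}v_i>M_{N'}+C_0\}$ satisfy $\P(\bigcup_lE_l)\le\frac14$.

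Let $G_l$ be the event that the configuration outside $\I_l$ is admissible and $|H|\le C_1\log L$ on $\B_l$. By Lemma \ref{lem:window}, $\P(G_l)\ge\frac34$ if $C_1$ is large. Put
\[
y=M_{N'}+C_0+C_1\log L+1,\qquad p_l=\nu_l\big(\max\nolimits_{\B_l}\xi_i>y\big).
\]
By Theorem \ref{thm:markov}, on $G_l$ the conditional probability of $E_l$ given the particles outside $\I_l$ is at least $p_l-C\epsilon_k$. The event $G_l\cap\bigcap_{l'\ne l}E_{l'}^c$ is determined by those particles and has probability at least $\frac12$. Finally, the events $E_l\cap\bigcap_{l'\ne l}E_{l'}^c$ are disjoint. Hence $\sum_l(p_l-C\epsilon_k)_+\le2$, and there is an $l$ with $p_l\le C\epsilon_k$.

\underline{Step 2: transfer to the edge.} Apply Theorem \ref{thm:tilt} to $\nu$ and this $\nu_l$. Summation by parts gives $|Q|\le C(1+S^2)$. By Lemma \ref{lem:window} and Theorem \ref{thm:markov}(a), for a suitable constant $C$ the set $\{S\le C,\ \max|\xi_i|\le4R\}$ has $\nu_l$-probability at least $\frac12$. Its $\nu$-probability is at most $1$, so the constant term in Theorem \ref{thm:tilt} is bounded above. For every $s\ge1$ we obtain
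\[
\nu\big(\max\nolimits_\B\xi_i>y\big)\le4\varepsilon_N+\nu(S>s)+Ce^{Cs^2}p_l .
\]
With $s=k^{1/10}$, and $q=20$ in Lemma \ref{lem:window}, the right side is at most $Ck^{-2}$.

In the window $\I$ we have $d\le n$, so Lemma \ref{lem:window} gives $\P(\max_\B|H(\gamma_i)|>ck)\le Ck^{-2}$ for any fixed $c>0$. By Theorem \ref{thm:markov}, $\P(\max_\B v_i>y+ck+1)\le Ck^{-2}$. Finally, $m_N-m_{N'}\ge\frac12\log(N/N')\ge\frac12(k\log2-\log(8L))$. If $\delta$ and $c$ are small and $k_0$ is large, then $y+ck+1\le M_N-ck$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:max} and \ref{thm:rigidity}}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{thm:max}]
\underline{The Gaussian case.} Sum Proposition \ref{prop:edge} over $k$, use Lemma \ref{lem:avg}(a) for the remaining labels, and use symmetry for the right edge. For every $t\in\R$ we get
\begin{equation}\label{eq:noedge}
\lim_{\delta\to0}\limsup_{N\to\infty}\P\Big(\max_{\min(j,N-j)\le\delta N}|v_j|>M_N+t\Big)=0.
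\end{equation}
By Proposition \ref{prop:bulk} and \eqref{eq:noedge}, $\E\exp(-c_\beta Z^\pm([\delta',\delta]))\to1$ as $\delta\to0$, uniformly in $\delta'<\delta$. The same holds near $1$. Hence $|Z^\pm|<\infty$ almost surely.

We have $\sup_\R(\pm h_N)=\sqrt\beta\pi(\max_j(\mp v_j)+\frac12)$. The suprema of $\eta_N^\pm$ over $[\delta,1-\delta]$ converge jointly with $(h_N,\eta_N^+,\eta_N^-)$. By \eqref{eq:noedge} we may let $\delta\to0$, which proves the theorem for $V(x)=2x^2$.

\underline{General potentials.} We use the change of variables of Shcherbina \cite{Shc}. Let $F_{\rm sc}$ be the distribution function of the semicircle law $\mu_{\rm sc}$, and let $T=F^{-1}\circ F_{\rm sc}$. Both densities are $\sqrt{1-x^2}$ times a positive analytic function. So $T$ extends to an analytic diffeomorphism between neighbourhoods of $[-1,1]$. The points $T^{-1}(\lambda_j)$ have the same $v_j$ with respect to $NF_{\rm sc}$ as the points $\lambda_j$ have with respect to $NF$.

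Let $\Gamma(x,y)=\log\frac{T(x)-T(y)}{x-y}$. By the Euler--Lagrange equations, the function
\[
\int\Gamma(x,y)\,d\mu_{\rm sc}(y)-\tfrac12V(T(x))+x^2
\]
is constant on $[-1,1]$. By analyticity it is constant nearby. On the event $A_N$ that all particles lie in a small fixed neighbourhood of $[-1,1]$, the law of $(T^{-1}(\lambda_j))_j$ therefore has density $c_Ne^{Q_N}$ with respect to the Gaussian $\beta$-ensemble, where
\[
Q_N=\frac\beta2\iint\Gamma\,d\fh\,d\fh+\Big(1-\frac\beta2\Big)\int\log T'\,d\fh .
\]
Under the Gaussian law, integration by parts shows that $Q_N$ is a continuous function of the primitive of $h_N$, up to $o(1)$.

For the ensemble \eqref{eq:model} we use two results of Borot and Guionnet \cite{BG}. First, $\P(A_N)\to1$. Second, for the ensemble confined to such a neighbourhood, $\E|\int(z-t)^{-1}d\fh(t)|^2$ is bounded uniformly in $N$, locally uniformly for $z$ outside the neighbourhood. By Cauchy's formula, $Q_N$ is then tight under this law as well.

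Lemma \ref{lem:lecam} now transfers the joint convergence, the conditional law given the field, and the finiteness of $|Z^\pm|$. The limit field is $X$, by the central limit theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigidity}]
By the contiguity just proved, Lemma \ref{lem:avg}(a) holds for general $V$ with probability tending to $1$, with $Cr_0$ in place of $r_0$. We work on this event. For $n_0\le j\le N-n_0$, Taylor's formula gives
\[
N\rho(\kappa_j)(\kappa_j-\lambda_j)=j-NF(\lambda_j)+\O(R^2/n_0)=\tfrac12-v_j+o(1).
\]

Now let $j<n_0$. Then $|j-NF(\lambda_j)|\le D:=C(\log N)^{2/3}$. If $j\ge2D$, this gives $N\rho(\kappa_j)|\lambda_j-\kappa_j|\le CD$. If $j<2D$, then $\lambda_j$ and $\kappa_j$ are both within $C(D/N)^{2/3}$ of $-1$, while $\rho(\kappa_j)\le C(D/N)^{1/3}$, and the same bound follows. The right edge is treated in the same way. Since $D=o(\log N)$, these labels do not contribute to the maximum.

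With probability tending to $1$, we therefore have
\[
\sqrt\beta\pi N\max_j\rho(\kappa_j)|\lambda_j-\kappa_j|=\max\Big(\sup_\R h_N,\ \sup_\R(-h_N)-\sqrt\beta\pi\Big)+o(1).
\]
By Theorem \ref{thm:max}, the probability that this is at most $\sqrt2(m_N+t)$ converges to
\[
\E\exp\big(-c_\beta e^{-2t}|Z^+|-c_\beta e^{-2t-\pi\sqrt{2\beta}}|Z^-|\big).\qedhere
\]
\end{proof}

\section{Proofs of the comparison theorems}\label{sec:proofs}

We return to the setting of Section \ref{sec:compare}. Constants depend only on $A$ and $\beta$. Write $\Delta(x)=\prod_{i<j}(x_j-x_i)$ for ordered configurations. The measure $\P^y$ has density proportional to
\[
\Delta(x)^\beta\prod_{i\in\I}e^{-\beta U_y(x_i)}\1_{y_p<x_i<y_{p+n+1}},\qquad U_y=U-\sum_{k\notin\I}\log|\cdot-y_k| .
\]
Let $\J=\{k:\gamma_k\in J\}$ and $\Uf=U-\sum_{k\notin\J}\log|\cdot-\gamma_k|$. The sawtooth $\sigma$ is bounded, so regularity and an integration by parts give
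\begin{equation}\label{eq:far}
\Uf'(x)=n\,\pv\int_J\frac{\varrho(t)}{x-t}\,dt+\O(1)
\end{equation}
on a fixed neighbourhood of $\bar I$. The error is bounded together with its first eight derivatives.

\subsection{Monotonicity and the proof of Theorem \ref{thm:markov}(a)}

\begin{lemma}\label{lem:holley}
For $a=1,2$, let $\mathbb Q_a$ be a probability measure on ordered configurations with density proportional to $\Delta(x)^\beta\prod_ie^{-\beta U_a(x_i)}\1_{l_{a,i}<x_i<r_{a,i}}$. Suppose that for all $i$ we have $l_{1,i}\le l_{2,i}$, $r_{1,i}\le r_{2,i}$, and $-U_1'\le-U_2'$ on $(l_{2,i},r_{1,i})$. Then there is a coupling of $x\sim\mathbb Q_1$ and $x'\sim\mathbb Q_2$ with $x_i\le x_i'$ for all $i$.
\end{lemma}

\begin{proof}
By Holley's inequality for densities on $\R^n$ \cite{Pre}, it is enough to check that the densities satisfy $q_1(x\wedge x')q_2(x\vee x')\ge q_1(x)q_2(x')$. We check this factor by factor. For the one-particle factors it is the hypothesis. For the factor of $\Delta$ with indices $i<j$, the only nontrivial case is, up to symmetry, $x_i\le x_i'<x_j'\le x_j$. Then
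\[
(x_j'-x_i)(x_j-x_i')-(x_j-x_i)(x_j'-x_i')=(x_j-x_j')(x_i'-x_i)\ge0.\qedhere
\]
\end{proof}

To prove Theorem \ref{thm:markov}(a), condition the gas on the particles whose labels lie outside $\I+3R$. With probability at least $1-\varepsilon$, all of these have $|v_k|\le R$. In that case $\lambda_{k+3R}>y_k$ for all $k\notin\I$ with $k\le N-3R$.

The conditioning configuration is then obtained from $y$ by moving particles to the right, adding $3R$ particles on the left, and removing $3R$ particles on the right. Each of these operations increases the force $-U_y'$. By Lemma \ref{lem:holley}, the conditional law of $(\lambda_{i+3R})_{i\in\I}$ dominates $\P^y$. Therefore
\[
(1-\varepsilon)\,\P^y\big(\max\nolimits_iv_i>4R\big)\le\P\big(\max\nolimits_jv_j>R\big)\le\varepsilon.
\]
The lower deviations are treated symmetrically, and (a) follows.

\subsection{Proof of Theorem \ref{thm:markov}(b)}

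By reflection it suffices to treat the sign $+$. We transport the reference gas by a map $T$ and show that the image dominates $\P^y$. Put $\epsilon_n=R^2\ell^{-3}/n=R^2n^{-2/5}$.

\underline{Step 1: the barrier.} Let $\Lambda g(x)=\pv\int\frac{g(x)-g(t)}{(x-t)^2}\,dt$. Define
\[
\Phi=H+10R\,b\quad\text{on }I_\ell,\qquad\Phi=u\quad\text{off }I_\ell .
\]
Then $\Lambda\Phi=0$ on $I_\ell$. For the part involving $H$ and $u$, this is M.~Riesz's formula for the Poisson kernel \cite[Chapter I]{Lan}. For $b\1_{I_\ell}$, it holds because the Hilbert transform of the arcsine density vanishes on its support.

We have $|H|\le R+1$, and $b\ge\frac12$ on $I_\ell\setminus I$. Hence
\begin{equation}\label{eq:margin}
\Phi\ge3R\quad\text{and}\quad\Phi-u\ge R\qquad\text{on }I_\ell\setminus I .
\end{equation}
Let $0\le\chi\le1$ be a smooth cutoff at scale $\ell$, equal to $1$ on $I_{\ell/4}$ and supported in $I_{\ell/2}$. Set
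\[
\phi=\chi\Phi,\qquad\psi=\phi/\varrho,\qquad T(x)=x+\psi(x)/n .
\]
The explicit formulas for $P$ and $b$ give $|\phi^{(k)}|+|\psi^{(k)}|\le CR\ell^{-k}$ for $k\le4$. Thus $T$ is an increasing diffeomorphism of $\R$, and
\begin{equation}\label{eq:Tshift}
\fn(Tx)=\fn(x)+\phi(x)+\O\big(R^2/n\big).
\end{equation}
By \eqref{eq:margin} and admissibility,
\begin{equation}\label{eq:near}
T\gamma_k>y_k\qquad\text{whenever }\gamma_k\in I_{\ell/4}\setminus I .
\end{equation}

\underline{Step 2: the transported gas.} Let $x$ have law $\P^\gamma$ conditioned on the box $\{\max_i|v_i|<8R\}$. By part (a), the box has probability at least $1-4\varepsilon$. Put $\Gamma(s,t)=\log\frac{Ts-Tt}{s-t}$ and $\omega=\sum_{i\in\I}(\delta_{x_i}-\delta_{\gamma_i})$. The density of $x'=(Tx_i)_i$ is proportional to
\[
\Delta(x')^\beta\exp\Big(-\beta\sum_i\tilde U(x_i')-\frac\beta2\iint\Gamma\,d\omega\,d\omega+\Big(\frac\beta2-1\Big)\int\log T'\,d\omega\Big),
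\]
where $\tilde U(Tx)=U_\gamma(x)+\sum_{j\in\I}\Gamma(x,\gamma_j)$.

On the box we have $\sum_i|x_i-\gamma_i|\le CR$. Moreover $|\partial_s\partial_t\Gamma|\le CR\ell^{-3}/n$ and $|(\log T')'|\le CR\ell^{-2}/n$. So the two terms involving $\omega$ are $\O(R\epsilon_n)=\O(n^{-1/4})$. Let $\mathbb Q$ be the gas with potential $\tilde U$, restricted to the image under $T$ of the box and of the constraint $\gamma_p<x_i<\gamma_{p+n+1}$. Then the law of $x'$ is within $Cn^{-1/4}$ of $\mathbb Q$ in total variation.

Since $\log|Tx-T\gamma_k|=\log|x-\gamma_k|+\Gamma(x,\gamma_k)$, and $T\gamma_k=\gamma_k$ for $k\notin\J$, we can write
\[
\tilde U(Tx)=U_{T\gamma}(Tx)+W(x),\qquad W(x)=\Uf(x)-\Uf(Tx)+\sum_{k\in\J}\Gamma(x,\gamma_k).
\]
Let $D(x,t)=\frac{\psi(x)-\psi(t)}{x-t}$, so that $\Gamma=\log(1+D/n)$. The derivatives of $D$ of order $k\le2$ are $\O(R\ell^{-1-k})$. Expanding the logarithm and replacing the sum by an integral, we get
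\[
\sum_{k\in\J}\partial_x\Gamma(x,\gamma_k)=\int_J\partial_xD(x,t)\varrho(t)\,dt+\O(\epsilon_n).
\]
By \eqref{eq:far} and Taylor's formula,
\[
\frac d{dx}\big(\Uf(x)-\Uf(Tx)\big)=-\frac d{dx}\Big(\psi(x)\,\pv\int_J\frac{\varrho(t)}{x-t}\,dt\Big)+\O(\epsilon_n).
\]
Adding the two estimates gives $W'(x)=-\frac d{dx}\pv\int\frac{\phi(t)}{x-t}\,dt+\O(\epsilon_n)=-\Lambda\phi(x)+\O(\epsilon_n)$. We also have $|\Lambda\phi|\le CR\ell^{-2}$ and $|T'-1|\le CR/(n\ell)$. Therefore, for $x\in(\gamma_p,\gamma_{p+n+1})$ and $x'=Tx$ with $x'<y_{p+n+1}$,
\begin{equation}\label{eq:force}
-\tilde U'(x')+U_y'(x')=\Lambda\phi(x)+\sum_{k\notin\I}\Big(\frac1{x'-T\gamma_k}-\frac1{x'-y_k}\Big)+\O(\epsilon_n).
\end{equation}

\underline{Step 3: comparison of the forces.} We claim that \eqref{eq:force} is positive. Consider first the terms with $\gamma_k\in I_{\ell/4}\setminus I$. By \eqref{eq:near}, we have $y_k<T\gamma_k<x'$ on the left of the window and $x'<y_k<T\gamma_k$ on the right. Each such term is therefore positive, and we discard it.

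For the other terms, all the points involved are at distance at least $\ell/8$ from $x$ and $x'$. A Riemann sum gives
\[
\sum_{\gamma_k\notin I_{\ell/4}}\Big(\frac1{x'-T\gamma_k}-\frac1{x'-\gamma_k}\Big)=\int_{I_{\ell/4}^c}\frac{\phi(t)}{(x-t)^2}\,dt+\O(\epsilon_n).
\]
Similarly,
\[
\sum_{\gamma_k\notin I_{\ell/4}}\Big(\frac1{x'-y_k}-\frac1{x'-\gamma_k}\Big)=\int\frac{\sum_{\gamma_k\notin I_{\ell/4}}(\1_{\gamma_k\le t}-\1_{y_k\le t})}{(x'-t)^2}\,dt=\int_{I_{\ell/4}^c}\frac{u(t)}{(x-t)^2}\,dt+\O(\epsilon_n).
\]
Here we used that the numerator is $\O(R)$ and equals $u\1_{I_{\ell/4}^c}$ except within distance $\O(R/n)$ of $\partial I_{\ell/4}$, and that $|x-x'|\le CR/n$.

Finally, $\phi=\Phi$ on $I_{\ell/4}$ and $\Lambda\Phi(x)=0$. Hence $\Lambda\phi(x)=\int_{I_{\ell/4}^c}\frac{\Phi(t)-\phi(t)}{(x-t)^2}\,dt$. Adding the three contributions and using \eqref{eq:margin}, we find that \eqref{eq:force} is at least
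\[
\int_{I_\ell\setminus I_{\ell/4}}\frac{\Phi(t)-u(t)}{(x-t)^2}\,dt-C\epsilon_n\ \ge\ \frac{R\ell}6-C\epsilon_n\ >\ 0,
\]
because $\epsilon_n/(R\ell)=Rn^{-1/5}\le n^{-3/20}$.

\underline{Step 4: conclusion.} Apply Lemma \ref{lem:holley} with $\mathbb Q_2=\mathbb Q$, and with $\mathbb Q_1$ equal to $\P^y$ conditioned on $\{\max_iv_i<5R\}$. The lower endpoints are ordered because $y_p<T\gamma_p$. The upper endpoints are ordered because $y_{p+n+1}<T\gamma_{p+n+1}$, and because \eqref{eq:Tshift} and $\phi\ge-R-1$ send the upper side of the box to $v_i\ge5R$. The forces are ordered by Step 3.

We now remove the two conditionings using part (a), and replace $\mathbb Q$ by the law of $x'$. This gives a coupling of $x\sim\P^y$ and $z\sim\P^\gamma$ such that, with probability at least $1-C(\varepsilon+n^{-1/4})$, the configuration $z$ lies in the box and $x_i\le Tz_i$ for all $i$. With $\xi_i=v_i(z)$, \eqref{eq:Tshift} then yields
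\[
v_i(x)\le\xi_i+\phi(\gamma_i)+\O\big(R^2/(n\ell)\big)\le\xi_i+H(\gamma_i)+CR\,b(\gamma_i),
\]
since $b\ge\sqrt\ell/2$ on $I$.\qed

\subsection{Proof of Theorem \ref{thm:tilt}}

Use the coordinate $s=(\fn(x)-p)/n$, and let $G$ be the inverse map, defined on $[-1/A,1+1/A]$. After relabelling, the quantiles become $t_k=(k-\frac12)/n$ and the particles become $s_i=t_i+\xi_i/n$. The set $\J$ and the range of the particles are now the same for both windows.

Put $\Gamma(s,t)=\log\frac{G(s)-G(t)}{s-t}$ and $\omega=\sum_{i\in\I}(\delta_{s_i}-\delta_{t_i})$. Up to a constant, the logarithm of the reference density in this coordinate is
\[
\beta\log\Delta(s)+\beta\sum_{i\in\I}\sum_{k\in\J\setminus\I}\log|s_i-t_k|+\frac\beta2\iint\Gamma\,d\omega\,d\omega+\int w\,d\omega,
\]
where
\[
w=\Big(1-\frac\beta2\Big)\log G'+\beta\sum_{k\in\J}\Gamma(\cdot,t_k)-\beta\,\Uf\circ G .
\]
The first two terms of the density do not depend on the window. By \eqref{eq:far} and a Riemann sum, on a neighbourhood of $[0,1]$,
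\begin{align*}
w'(s)&=\beta n\int_{-1/A}^{1+1/A}\partial_s\Gamma(s,t)\,dt-\beta n\,\pv\int_{-1/A}^{1+1/A}\frac{G'(s)\,dt}{G(s)-G(t)}+\O(1)\\
&=-\beta n\,\pv\int_{-1/A}^{1+1/A}\frac{dt}{s-t}+\O(1),
\end{align*}
with errors bounded in $C^4$. The main term does not depend on the window either.

Denote the objects of the second window by $\tilde\Gamma$ and $\tilde w$. We have shown that
\[
\log\frac{d\nu}{d\tilde\nu}=\mathrm{const}+\frac\beta2\iint(\Gamma-\tilde\Gamma)\,d\omega\,d\omega+\int(w-\tilde w)\,d\omega,
\]
and that $a_2=\frac\beta2\partial_s\partial_t(\Gamma-\tilde\Gamma)$ and $a_1=(w-\tilde w)'$ are bounded in $C^3$. For $\max_i|\xi_i|\le4R$, Taylor expansion at the points $t_i$ turns the last two terms into $Q(\xi)+\O(R^3/n)$.\qed

\end{document}
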